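\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{remintro}{Remark}

\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
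\newcommand{\HH}{\mathbb H}
\newcommand{\hH}{\widehat{\mathbb H}}
\newcommand{\OC}{\mathcal O}
\newcommand{\Of}{\mathscr O}
\newcommand{\CC}{\mathcal C}
\newcommand{\NC}{\mathcal N}
\newcommand{\XG}{\mathfrak X}

\title{Equations for all the coverings of the Drinfeld symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\mathbb Q_p$ and let $(\Sigma^n)_{n\ge1}$ be the Drinfeld tower over the symmetric space of dimension $d$. Junger found a global equation for the tame covering $\Sigma^1$. We give equations for $\Sigma^n$ for all $n$, $d$ and $K$. They come from a closed determinantal formula for the logarithm of the universal special formal module. Over a maximal simplex of the building we obtain $d+1$ polynomial equations in $d+1$ variables. Over the whole space we obtain an infinite system of linear and quadratic equations, which also holds integrally. Finally we show that, for $n\geq2$, the covering $\Sigma^n$ cannot be defined by a global equation in one variable.
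\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $\F_q$. Let $d\ge1$, and put $h=d+1$ and $N=q^h-1$. We write $\HH$ for the complement of the $K$-rational hyperplanes in $\mathbb P^d_{\breve K}$ and $\hH$ for its semistable formal model. Let $D$ be the division algebra of invariant $1/h$ over $K$, with uniformizer $\Pi$. By Drinfeld's theorem \cite{Dri}, $\hH$ carries a universal special formal $\OC_D$-module $\XG$. The generic fibres
\[
\Sigma^n=\XG[\Pi^n]^{\rm rig}\setminus\XG[\Pi^{n-1}]^{\rm rig}
\]
are Galois coverings of $\HH$ with group $(\OC_D/\Pi^n)^*$.

Equations are known for $n=1$. After the local computations of Teitelbaum \cite{Tei2}, Wang \cite{Wan} and Pan \cite{Pan}, Junger \cite{Jun} proved that $\Sigma^1$ is the Kummer covering $T^N=\varpi u^{q-1}$ for an explicit unit $u$ on $\HH$. These works rest on Raynaud's classification, which applies to $\XG[\Pi]$ only. Moreover $\Sigma^2\to\Sigma^1$ is not of Kummer type, by Taylor \cite{Tay}. Over a local field of characteristic $p$, where $\XG$ is additive, Genestier \cite{Gen} described the whole tower. For $p$-adic fields, $\XG$ itself has been studied explicitly when $d=1$, by Teitelbaum \cite{Tei1} and by Bartling \cite{Bar}, who constructs its display for $K=\mathbb Q_p$. The difficulty of gluing such descriptions when $d>1$ is pointed out in \cite{Bar} and in the introduction of \cite{Van}.

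We treat all levels, in all dimensions. Let $z_0,\dots,z_d$ be the homogeneous coordinates, and define $z_i$ for all $i\in\Z$ by $z_{i-h}=\varpi z_i$. For variables $Y_i$ indexed by $\Z/h\Z$, put
\[
L_k(Y)=\sum_{i\in\Z}z_i\,Y_i^{q^{i-k}} .
\]
Let $I=(\Z[1/p]_{>0})^h$ and $I_0=(\Z[1/p]_{\ge0})^h$. For $a\in I$ and $c\in I_0$, consider the Laurent series in $z$
\begin{equation}\label{eq:kappa}
\kappa_{a,c}(z)=\CT\ \frac{Y'^{\,a}\,Y^{-c}}{\prod_{k=0}^d\bigl(L_k(Y')-L_k(Y)\bigr)} .
\end{equation}
Here the $k$-th factor is inverted by a geometric series around its term $z_kY'_k$, and $\CT$ is the constant term in $Y$ and $Y'$. Finally, let $\omega$ be the natural model of $\Of(-h)$ on $\hH$ (see \ref{ss:frames}). Our main result is the following.

\begin{theointro}\label{thA}
The series $\kappa_{a,c}$ converge for $|z_0|<\dots<|z_d|<|z_0/\varpi|$ and extend to global sections of $\omega$ on $\hH$. There are global sections $(\theta_a)_{a\in I}$ of $\omega$ on $\XG$ in terms of which $\XG[\Pi^n]$ is defined, for every $n\ge0$, by the equations
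\begin{align}
\theta_a\theta_b&=\sum_{c\in I_0}\kappa_{a,c}\,\theta_{b+c}&&(a,b\in I),\tag{$Q$}\\
0&=\sum_{c\in I_0\setminus\{0\}}\kappa_{a,c}\,\theta_{b+q^nc}&&(a,b\in I).\tag{$T_n$}
\end{align}
More precisely, for every morphism $\Spec B\to\hH$, the map $P\mapsto(\theta_a(P))_a$ is a bijection from $\XG[\Pi^n](B)$ onto the set of solutions in $\omega_B$ which generate $\omega_B$ and vanish for $a$ outside a bounded set.

The fibre of $\Sigma^n$ at any $z\in\HH(C)$ is the set of nonzero bounded families $(\theta_a)$, tending to $0$ as $|a|\to\infty$, which satisfy $(Q)$ and $(T_n)$ but not $(T_{n-1})$.
\end{theointro}

The proof relies on a closed formula for $\XG$, which also gives finite systems of equations over the maximal simplices of the building. A \emph{frame} is a sequence $(\ell_i)_{i\in\Z}$ of $K$-rational linear forms with $\ell_{i-h}=\varpi\ell_i$ and $\det(\ell_0,\dots,\ell_d)\in\OC_K^*$. It determines a maximal simplex $\sigma$ and an affine open $\hH_\sigma=\Spf A_\sigma$, with coordinates $x_i=\ell_i/\ell_{i+1}$ satisfying $x_0\cdots x_d=\varpi$. For $i\in\Z$ and $m\ge0$, put
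\begin{equation}\label{eq:beta}
\beta_{i,m}=\frac{1}{\ell_{i+1}^{q^{m+1}}\cdots\ell_{i+d}^{q^{m+d}}}\,
\det\begin{pmatrix}
\ell_i&\cdots&\ell_{i+d}\\
\ell_i^{q^{m+1}}&\cdots&\ell_{i+d}^{q^{m+1}}\\
\vdots&&\vdots\\
\ell_i^{q^{m+d}}&\cdots&\ell_{i+d}^{q^{m+d}}
\end{pmatrix}\ \in\ \ell_i\,\Z[x_0,\dots,x_d].
\end{equation}
For example, $\beta_{i,m}=\ell_i(1-x_i^{q^{m+1}-1})$ when $d=1$.

\begin{theointro}\label{thB}
\begin{enumerate}
\item For every frame, $\XG|_{\hH_\sigma}$ has coordinates $(y_i)_{i\in\Z/h\Z}$ in which its logarithm is
\begin{equation}\label{eq:log}
\Log_k(y)=\sum_{m\ge0}\beta_{k+m,m}\,y_{k+m}^{q^m}\qquad(k\in\Z).
\end{equation}
The action of $\OC_D$ is given by $\Log_k\circ\,\Pi=\Log_{k-1}$, and by $y_i\mapsto\zeta^{q^{-i}}y_i$ for $\zeta\in\mu_N$. The coordinates attached to two frames are glued by equating the logarithms.
\item For $n\ge1$, the restriction of $\Sigma^n$ to $\HH_\sigma$ is defined by
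\[
\Log_0(y)=\dots=\Log_d(y)=0,\qquad
\max_i\left|\frac{y_i^{Nq^{n-1}}}{x_ix_{i+1}^q\cdots x_{i+d}^{q^d}}\right|=1 .
\]
Keeping only the terms $m<2(n+d)$ in \eqref{eq:log} gives an isomorphic covering.
\end{enumerate}
\end{theointro}

The most direct extension of Junger's theorem would be a monic equation $f(z,T)=0$ for $\Sigma^n$ over all of $\HH$. We show that there is none.

\begin{theointro}\label{thC}
Let $n\ge2$. Every analytic function on $\Sigma^n_C$ takes the same value at two distinct points of some fibre of $\Sigma^n_C\to\Sigma^1_C$. In particular, $\Sigma^n_C$ embeds neither in the affine line over $\HH_C$ nor in the affine line over $\Sigma^1_C$.
\end{theointro}

\begin{remintro}
\begin{itemize}
\item For $n=1$, Theorem \ref{thB} gives back the known Kummer equation (Remark \ref{rem:one}).
\item The system of Theorem \ref{thA} has infinitely many variables. Over a quasi-compact open, finitely many $\theta_a$ already embed $\XG[\Pi^n]$. We do not give a finite system valid on all of $\HH$.
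\item The series \eqref{eq:kappa} determines $\kappa_{a,c}$ by analytic continuation. On any chart and modulo any power of $\varpi$, it is also given by a finite residue computation (see \ref{ss:theta}).
\end{itemize}
\end{remintro}

Let us describe the method. Over a vertex, Drinfeld's idea of using a critical index suggests that the Cartier module should contain curves whose logarithms have constant coefficients. This leads to a description of that module in which no frame appears. The determinants \eqref{eq:beta} are integral at all the vertices of $\sigma$ at once, which gives both the existence of the formal group and the gluing. We identify the result with $\XG$ by equivariance. The $\theta_a$ are residues along the map from the universal cover of $\XG$ to $\XG$. The use of this cover and of the quasi-logarithms $L_k$ comes from the work of Faltings, Fargues and Scholze--Weinstein on the two towers \cite{Fal,FGL,SW}.

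\subsection*{Conventions}
We write $\OC=\OC_K$, and $\breve K$ for the completed maximal unramified extension of $K$. The field $C$ is a completed algebraic closure, with valuation normalized by $v(\varpi)=1$, and we fix compatible rational powers of $\varpi$ in $C$. A bar denotes a class in the residue field. We have $\OC_D=\OC[\mu_N,\Pi]$, with $\Pi^h=\varpi$ and $\Pi\zeta=\zeta^q\Pi$, and we identify $\mu_N$ with $\mu_N(\breve K)$. The variables $x_i,y_i,t_i,Y_i$ are $h$-periodic in $i$. We use freely Moore's formula in characteristic $p$:
\[
\det(u_a^{q^b})_{0\le a,b\le e}=\prod_{a=0}^e\ \prod_{c\in\F_q^a}(u_a+c_1u_{a-1}+\dots+c_au_0).
\]

\section{The Drinfeld symmetric space}

\subsection{Frames and simplices}\label{ss:frames}
We refer to \cite[\S1]{Jun} for this subsection. Let $E=\bigoplus_{j=0}^dKz_j$. A frame defines lattices $M_i=\sum_{j\le i}\OC\ell_j\subset E$, whose classes are the vertices of $\sigma$. Every maximal simplex arises in this way. The index $i$ is determined by the volume of $M_i$, independently of the frame. We call $(z_i)$ the standard frame.

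The ring $A_\sigma$ is the completion of the localization of $\OC_{\breve K}[x_0,\dots,x_d]/(x_0\cdots x_d-\varpi)$ at the elements
\[
1+c_1x_{i-1}+\dots+c_dx_{i-1}\cdots x_{i-d}\qquad(i\in\Z/h\Z,\ c\in\OC^d).
\]
The faces $\tau$ of $\sigma$ correspond to opens $\hH_\tau=\Spf A_\tau$, with generic fibres $\HH_\tau$, along which the charts are glued. We use two facts.
\begin{itemize}
\item[(H1)] For $z\in\HH_\sigma(C)$, call \emph{block} a maximal interval $J\subset\Z$ on which $|\ell_i(z)|$ is constant. For $j\in J$, the residues of the $\ell_i(z)/\ell_j(z)$, $i\in J$, are linearly independent over $\F_q$. If $z$ lies over the vertex $[M_j]$, the blocks are the translates of $[j-d,j]$ by $h\Z$.
\item[(H2)] A function on $\HH_\tau$ lies in $A_\tau$ if it is bounded by $1$ over every vertex of $\tau$ (see \cite[Lemme 5.3]{Jun} and its proof).
\end{itemize}
Let $T_i\subset\Of(1)$ be the lattice generated by $\ell_i$ on $\hH_\sigma$. Over $[M_j]$ it is generated by $M_j$ whenever $j-h<i\le j$. By (H2), the $T_i$ therefore glue to invertible sheaves on $\hH$. We have $T_{i-1}\subset T_i$ and $T_{i-h}=\varpi T_i$. We put $\omega=(T_0\otimes\dots\otimes T_d)^{-1}$.

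\subsection{Modular interpretation}\label{ss:mod}
Let $H$ be the reduction of the formal $\OC$-module with logarithm $\sum_{n\ge0}\varpi^{-n}t^{q^{hn}}$. The ring $\OC_D$ acts on it over $\bar\F_q$ by $\Pi(t)=t^q$ and $\zeta(t)=\zeta t$. Let $\Phi=H^h$, with coordinates $t_0,\dots,t_d$, where we now let $\zeta$ act on $t_j$ by $\zeta^{q^{-j}}$. This formal $\OC_D$-module has $\OC$-height $h^2$. It is \emph{special}: each of the characters $\zeta\mapsto\zeta^{q^{-j}}$ occurs once in its Lie algebra.

\begin{theo}[\cite{Dri}; see also \cite{BC,Van}]\label{th:dr}
Consider the functor of pairs $(X,\rho)$, where $X$ is a special formal $\OC_D$-module of $\OC$-height $h^2$ and $\rho\colon\Phi\to X$ is an $\OC_D$-linear quasi-isogeny of height $0$ modulo $\varpi$. It is represented by $\hH$. The isomorphism is equivariant for the self-quasi-isogenies of $\Phi$ of height $0$, through an isomorphism of algebraic groups $\mathrm{Aut}^0_D(\Phi)\cong\GL_h$.
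\end{theo}

The isomorphism can be changed by an element of $\PGL_h(K)$, and we fix it in \ref{ss:end}. This choice does not affect the coverings. Indeed, every element of $\GL_h(K)$ lifts to an automorphism of $\Sigma^n$, which acts on the Galois group as conjugation by a power of $\Pi$.

\section{Construction of a special formal module}

\subsection{Curves}\label{ss:curves}
Let $A$ be a torsion-free $\OC$-algebra and $\mathfrak g$ a free $A[1/\varpi]$-module of rank $h$. A \emph{curve} is a series $\gamma(t)=\sum_{m\ge0}g_mt^{q^m}$ with $g_m\in\mathfrak g$. We put
\[
V\gamma(t)=\gamma(t^q),\qquad[a]\gamma(t)=\gamma(at),\qquad F\gamma(t)=\varpi\sum_{m\ge0}g_{m+1}t^{q^m}.
\]
We use Cartier theory in the following form (\cite[\S1]{Dri}, \cite[II.1]{BC}; see also \cite{Haz}). Suppose that the linear coefficients of $\gamma_0,\dots,\gamma_d$ form a basis of $\mathfrak g$. Call \emph{integral} the curves $\sum_{m,j}V^m[a_{m,j}]\gamma_j$ with $a_{m,j}\in A$. If all the $F\gamma_i$ are integral, then $\Log(y)=\sum_i\gamma_i(y_i)$ is the logarithm of a formal $\OC$-module over $A$, whose Cartier module is the set of integral curves. In particular, if $\Exp$ denotes the inverse of $\Log$, then $\Exp\gamma(t)$ has coefficients in $A$ for every integral $\gamma$.

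We take for $\mathfrak g$ the vector bundle
\[
\mathfrak g=\{(w_k)\in\Of(1)^{\Z}: w_{k-h}=\varpi w_k\}
\]
on $\HH$, on which $D$ acts by $(\Pi w)_k=w_{k-1}$ and $(\zeta w)_k=\zeta^{q^{-k}}w_k$. Let $\mathbf e_k(u)$ be the element with $w_k=u$ and $w_{k'}=0$ for $k'\not\equiv k\pmod h$. To an integer $i$ and a sequence $b=(b_m)_{m\ge0}$ of sections of $\Of(1)$ we attach the curve
\[
\gamma_i^b(t)=\sum_{m\ge0}\mathbf e_{i-m}(b_m)\,t^{q^m}.
\]
Put $Vb=(0,b_0,b_1,\dots)$, $Sb=(b_1,b_2,\dots)$ and $[a]b=(a^{q^m}b_m)_m$. Then
\begin{equation}\label{eq:ops}
\Pi\gamma_i^b=\gamma_{i+1}^b,\qquad V\gamma_i^b=\gamma_{i+1}^{Vb},\qquad[a]\gamma_i^b=\gamma_i^{[a]b},\qquad F\gamma_i^b=\gamma_{i-1}^{\varpi Sb}.
\end{equation}
Given a frame, put $\beta_i=(\beta_{i,m})_m$ and $\gamma_i=\gamma_i^{\beta_i}$. Then $\gamma_{i+h}=\gamma_i$, and the $k$-th component of $\sum_{i=0}^d\gamma_i(y_i)$ is \eqref{eq:log}.

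\subsection{Integral sequences over a vertex}
Let $z\in\HH(C)$ lie over a vertex. The lattices in the class of this vertex are written $M_j$, where $j$ runs through a class modulo $h$. In this subsection we evaluate everything at $z$ and identify the fibre of $\Of(1)$ with $C$.

Let $W=W_{\OC}(\OC_{C^\flat})$ be the ring of ramified Witt vectors of the tilt, with Frobenius $\varphi$. For $m\in\Z$, let $\vartheta_m\colon W\to\OC_C$ be Fontaine's map composed with $\varphi^m$. It is an $\OC$-algebra homomorphism with $\vartheta_m([\eta])=(\eta^{q^m})^\sharp$. For $\xi=\sum\xi_k\otimes e_k\in W\otimes_{\OC}E$, put $\xi(m)=\sum\vartheta_m(\xi_k)e_k(z)$. Let $\NC_i=\prod_{m\ge0}\varpi T_{i-m}$. For $j-h\le i\le j$ we define a group of sequences by
\[
\CC_i=\bigl\{(\xi(m))_{m\ge0}:\ \xi\in W\otimes M_j,\ \ \xi(m)\in\varpi T_j\text{ for }i-j\le m<0\bigr\}+\NC_i .
\]
No frame enters this definition.

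\begin{lem}\label{lem:C}
The two definitions of $\CC_{j-h}$, by means of $M_j$ and of $M_{j-h}$, agree. For every $i$ and every $b\in\CC_i$:
\begin{enumerate}
\item $b_0\in T_i$, and $[a]b\in\CC_i$ for $a\in\OC_C$;
\item $b\in\CC_{i+1}$ and $\varpi Sb\in\CC_{i-1}$;
\item if $b_0=0$, then $Sb\in\CC_{i-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $T_j=\OC_C$. The group defined by $M_{j-h}=\varpi M_j$ is clearly contained in the one defined by $M_j$. Conversely, let $\xi\in W\otimes M_j$ satisfy $\xi(-n)\in\varpi\OC_C$ for $1\le n\le h$. In a basis $(e_k)$ of $M_j$, write $\xi=\xi'+\varpi\xi''$ with $\xi'=\sum[\eta_k]\otimes e_k$. Choose $e_k^\flat\in\OC_{C^\flat}$ with $(e_k^\flat)^\sharp=e_k(z)$. The hypothesis says that $v(\sum_ke_k^\flat\eta_k^{q^{-n}})\ge1$, whence
\[
v\Bigl(\sum_k(e_k^\flat)^{q^n}\eta_k\Bigr)\ge q\qquad(1\le n\le h).
\]
The matrix of this system is invertible over $\OC_{C^\flat}$, by (H1) and Moore's formula. Thus $v(\eta_k)\ge q$, and $v(\xi'(m))\ge q^{m+1}\ge m+2$ for $m\ge0$. So the sequence of $\xi'$ lies in $\NC_{j-h}$. This proves the first assertion.

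For the rest, choose $j$ with $j-h<i\le j$, and use $M_j$ to describe both $\CC_i$ and $\CC_{i-1}$. It is then clear that $b_0\in T_i$ and that $\CC_{i-1}\subset\CC_i$. The operator $[a]$ is induced by multiplication by $[\eta]$, where $\eta^\sharp=a$. The operator $S$ is induced by $\varphi$ and maps $\NC_i$ to $\NC_{i-1}$. The element $\varpi\varphi(\xi)$ always satisfies the conditions for $\CC_{i-1}$. If $b_0=0$, then $\xi(0)\in\varpi T_j$, so $\varphi(\xi)$ itself satisfies them.
\end{proof}

\subsection{Explicit computations}
Fix a frame. Expanding \eqref{eq:beta} over the permutations $\pi$ of $[0,d]$ gives
\begin{equation}\label{eq:expand}
\beta_{i,m}=\sum_\pi\sgn(\pi)\,\ell_{i+\pi(0)}\,u_\pi^{q^m},\qquad u_\pi=\prod_{b=1}^d(\ell_{i+\pi(b)}/\ell_{i+b})^{q^b}.
\end{equation}
Let $(\epsilon_0,\dots,\epsilon_d)=(0,q,\dots,q^d)$. Then $u_\pi$ is a monomial in $x_i,\dots,x_{i+d-1}$, in which $x_{i+c}$ has exponent $\sum_{\pi(b)\le c}\epsilon_b-\sum_{b\le c}\epsilon_b$. This exponent is $0$ if $\pi$ preserves $[0,c]$, and at least $2$ otherwise. Consequently:
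\begin{itemize}
\item[$(*)$] In the monomial $\ell_{i+\pi(0)}u_\pi^{q^m}/\ell_i$, the exponent of $x_{i+c}$ is $0$ if $\pi$ preserves $[0,c]$, and is at least $2q^m-1\ge m+1$ otherwise.
\end{itemize}
In particular $\beta_{i,m}/\ell_i\in\Z[x]$. By Moore's formula, $\beta_{i,0}/\ell_i$ is a unit of $A_\sigma$.

Let $\tau$ be a face of $\sigma$. We say that a sequence $b$ of sections of $\Of(1)$ on $\HH_\tau$ is \emph{$i$-integral} if $b(z)\in\CC_i$ for every $z$ lying over a vertex of $\tau$.

\begin{lem}\label{lem:int}
\begin{enumerate}
\item The following sequences are $i$-integral: $\beta_i$; the constant sequence $\ell$, for $\ell\in\varpi M_i$; and $(\varpi\ell_i,0,0,\dots)$.
\item If $b$ is $i$-integral, then $\gamma_i^b=\sum_{m\ge0}V^m[a_m]\gamma_{i-m}$ with all $a_m\in A_\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $z$ lie over $[M_j]$, with $c=j-i\in[0,d]$, so that $v(x_{i+c})=1$. By $(*)$, the permutations which do not preserve $[0,c]$ contribute an element of $\NC_i$ to $\beta_i$. Choose $\ell_{i+a}^\flat\in C^\flat$ with $(\ell_{i+a}^\flat)^\sharp=\ell_{i+a}(z)$, for $0\le a\le d$, and let $u_\pi^\flat\in\OC_{C^\flat}$ be the corresponding monomials. The other permutations contribute the sequence of
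\[
\xi=\sum_{\pi[0,c]=[0,c]}\sgn(\pi)\,[u_\pi^\flat]\otimes\ell_{i+\pi(0)}\ \in\ W\otimes M_j .
\]
For $1\le b\le c$ we have $\xi(-b)=0$, because the terms of $\pi$ and $\pi\circ(0\ b)$ cancel. Hence $\beta_i\in\CC_i$. For the constant sequence, take $\xi=1\otimes\ell$. The last sequence lies in $\NC_i$.

(2) By Lemma \ref{lem:C}(1) and (H2), $a_0=b_0/\beta_{i,0}$ lies in $A_\tau$. By Lemma \ref{lem:C}(3), we have $b-[a_0]\beta_i=Vb'$, where $b'$ is $(i-1)$-integral. We iterate and use \eqref{eq:ops}.
\end{proof}

\begin{prop}\label{prop:X}
The formulas of Theorem \ref{thB}(1) define a special formal $\OC_D$-module $X$ on $\hH$. It is equivariant under $G^0=\{g\in\GL_h(K):|\det g|=1\}$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:C}(2) and \ref{lem:int}, the curves $F\gamma_i$ and $\Pi\gamma_i$ are integral over $A_\sigma$. The first fact gives a formal $\OC$-module over $A_\sigma$ with logarithm \eqref{eq:log}. The series $\Exp(\Pi\Log y)$ is the sum, for the group law, of the $\Exp\Pi\gamma_i(y_i)$. By the second fact it has coefficients in $A_\sigma$. The action of $\zeta$ is the stated one, so the module is special.

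Consider a second frame, whose simplex meets $\sigma$ along $\tau$. Its sequences $\beta'_i$ are $i$-integral, a notion which involves no frame. So its curves $\gamma'_i$ are integral over $A_\tau$, and $\Exp\circ\Log'$ has coefficients in $A_\tau$. By symmetry it is an isomorphism. These isomorphisms are $\OC_D$-linear and satisfy the cocycle condition. Finally, $G^0$ acts on $\mathfrak g$ and permutes the frames, so it acts on $X$.
\end{proof}

The last sequence in Lemma \ref{lem:int}(1) shows that $\Exp(w)$ is an integral power series in the $w_k/\varpi\ell_k$. Hence, for $e\ge1$,
\begin{equation}\label{eq:small}
w_k\in\varpi^{e+1}T_k\text{ for all }k\quad\Longrightarrow\quad\Exp(w)\equiv0\pmod{\varpi^e}.
\end{equation}

\section{Description of $X[\Pi^n]$ over a maximal simplex}

\subsection{Two lemmas on valuations}
Fix a frame and a point $z\in\HH_\sigma(C)$. Put
\[
\delta_i=v(x_i),\qquad\alpha_i=\frac1N\,v(x_ix_{i+1}^q\cdots x_{i+d}^{q^d}).
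\]
Then $q\alpha_{i+1}=\alpha_i+\delta_i$ and $1/N\le\alpha_i\le q^d/N<1$. For $y\in X_z(\OC_C)=\mathfrak m_C^h$, put $s(y)=\min_iv(y_i)/\alpha_i$. If $y\ne0$ and $s=s(y)$, let $\bar y_i$ be the residue of $y_i/\varpi^{s\alpha_i}$, so that $\bar y\ne0$.

The term $\beta_{i,i-k}y_i^{q^{i-k}}$ of $\Log_k(y)$ has valuation at least $f_k(i)$, where
\begin{equation}\label{eq:f}
f_k(i)=v(\ell_i)+sq^{i-k}\alpha_i,\qquad f_k(i+1)-f_k(i)=(sq^{i-k}-1)\,\delta_i .
\end{equation}

\begin{lem}\label{lem:trop}
Suppose that $s=s(y)\notin\{1,q^{-1},q^{-2},\dots\}$, and let $m\ge0$ be minimal with $sq^m>1$. Then $v(\Log_ky)\ge f_k(k+m)$ for all $k$, with equality for some $k$.
\end{lem}

\begin{proof}
By \eqref{eq:f}, the minimum of $f_k$ on $[k,\infty)$ is attained exactly at the indices $i\ge k$ in the block of $k+m$. This gives the inequality.

Choose a block $J$ containing an index $i$ with $\bar y_i\neq0$. Let $j=\max J$ and normalize $\ell_j(z)=1$. For $k+m\in J$, the residue of $\Log_k(y)/\varpi^{f_k(k+m)}$ is
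\[
\Lambda_k=\sum_{i\in J,\ i\ge k}\bar\beta_{i,i-k}\,\bar y_i^{q^{i-k}}.
\]
For $i\in J$ and $k\in\Z$, let $\Delta_i(k)$ be the determinant with rows $(\bar\ell_l^{q^e})_{i\le l\le j}$, for $e=k,i+1,i+2,\dots,j$. Since $\bar x_j=0$, only the permutations preserving $[0,j-i]$ contribute to $\bar\beta_{i,i-k}$, by $(*)$. Their sum is a product of two determinants, and we obtain
\[
\bar\beta_{i,i-k}^{\,q^k}=c_i\,\Delta_i(k)\qquad(k\le i),
\]
with $c_i$ independent of $k$. Here $c_i\ne0$ because $\bar\beta_{i,0}\ne0$. As $\Delta_i(k)=0$ for $i<k\le j$, expansion along the first rows gives
\begin{equation}\label{eq:tau}
\Lambda_k^{q^k}=\sum_{i\in J}c_i\,\bar y_i^{q^i}\Delta_i(k)=\sum_{l\in J}\nu_l\,\bar\ell_l^{q^k}\qquad(k\le j),
\end{equation}
with $\nu_l$ independent of $k$. If $l\in J$ is minimal with $\bar y_l\ne0$, then $\nu_l$ is the product of $c_l\bar y_l^{q^l}$ and a nonzero Moore determinant. So $\nu\ne0$. By (H1) and Moore's formula, \eqref{eq:tau} cannot vanish for $|J|$ consecutive values of $k$.
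\end{proof}

\begin{lem}\label{lem:Pi}
If $s(y)<1$, then $s(\Pi y)=q\,s(y)$. If $s(y)=1$, then $s(\Pi y)\ge q$. The reduction of $\Pi$ modulo $\mathfrak m_C$ is finite of degree $q^h$.
\end{lem}

\begin{proof}
Let $\Pi_k\in\OC_C[[y]]$ be the $k$-th coordinate of $\Pi$. Its monomials are nonconstant and transform under $\mu_N$ like $y_{k-1}$. Give $y_i$ the weight $\alpha_i$. Replacing a factor $y_i^q$ by $y_{i-1}$ preserves the character and does not increase the weight. The $N$ nonconstant monomials with all exponents $<q$ have distinct characters. So repeated replacements lead from any monomial of $\Pi_k$ to $y_{k-1}$, and the last replacement starts from $y_k^q$. Thus every monomial other than $y_{k-1}$ has weight at least $q\alpha_k$. The coefficient of $y_{k-1}$ is $\beta_{k-1,0}/\beta_{k,0}$, of valuation $\delta_{k-1}=q\alpha_k-\alpha_{k-1}$.

It follows that $s(\Pi y)\ge qs(y)$ for $s(y)\le1$. It also follows that the reduction of $\Pi_k$ is $Q_k+(\text{terms of higher weight})$, with $Q_k$ homogeneous of weight $q\alpha_k$. Moreover, if $s=s(y)<1$, the residue of $\Pi_k(y)/\varpi^{qs\alpha_k}$ is $Q_k(\bar y)$.

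We claim that the $Q_k$ have no common zero other than $0$. Otherwise there is a point $y$ with $1/q<s=s(y)<1$ and $s(\Pi y)>qs>1$. For every $k$, we then have
\[
v(\Log_{k-1}y)=v(\Log_k\Pi y)>v(\ell_k)+qs\alpha_k=f_{k-1}(k).
\]
This contradicts Lemma \ref{lem:trop} with $m=1$. The claim proves the first assertion. It also shows that $(Q_k)$ is a regular sequence, so the reduction of $\Pi$ has degree $\prod_k(q\alpha_k)/\prod_k\alpha_k=q^h$.
\end{proof}

Every closed point of $\hH$ lifts to a $C$-point. Hence $\Pi$ is an isogeny of degree $q^h$,\footnote{Let $B$ be reduced and of finite type over $\bar\F_q$, and let $\mathfrak a\subset(y)B[[y]]$ be an ideal of colength $e$ at every closed point. The quotients by $\mathfrak a+(y)^e$ and by $\mathfrak a+(y)^{e+1}$ are both locally free of rank $e$, hence equal. So $(y)^e\subset\mathfrak a$, and $B[[y]]/\mathfrak a$ is locally free of rank $e$. We apply this to $B=A_\sigma/\varpi$.\label{fn}} and $X$ is a $p$-divisible group of $\OC$-height $h^2$.

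\subsection{The equations}

\begin{prop}\label{prop:eq}
The assertions of Theorem \ref{thB}(2) hold for $X[\Pi^n]^{\rm rig}\setminus X[\Pi^{n-1}]^{\rm rig}$.
\end{prop}

\begin{proof}
The logarithm is étale on the open unit polydisc over $\HH_\sigma$, and its zeros are the torsion points. Both spaces are therefore reduced, and it suffices to compare their $C$-points. Let $y\ne0$ be a torsion point. By Lemma \ref{lem:trop}, $s(y)=q^{1-n}$ for some $n\ge1$. By Lemma \ref{lem:Pi}, $s(\Pi^{n-1}y)=1$ and $s(\Pi^ny)>1$. So $\Pi^{n-1}y\ne0$ and $\Pi^ny=0$. The condition $s(y)=q^{1-n}$ is the one in the statement.

For the truncation, consider the relative polydisc $\mathbb B=\{s(y)\ge q^{1-n}\}$. On $\mathbb B$, a term of $\Log_k/\ell_k$ of index $m\ge2(n+d)$ has valuation at least
\[
q^{m+1-n}/N-\lceil m/h\rceil\ \ge\ 2^{\lceil m/2\rceil}-\lceil m/2\rceil\ \ge\ 2 .
\]
Let $R(y)\in\mathfrak g$ be the sum of the omitted terms. By \eqref{eq:small}, the map $\psi(y)=y-_X\Exp R(y)$ is congruent to the identity modulo $\varpi$. All the radii of $\mathbb B$ are at least $|\varpi|^{q^d/N}>|\varpi|$. By successive approximation, $\psi$ is thus an automorphism of $\mathbb B$ over $\HH_\sigma$, and it preserves the locus $s(y)=q^{1-n}$. Finally, $\Log\circ\,\psi$ is the truncated logarithm.
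\end{proof}

\begin{rem}\label{rem:one}
Take $n=1$ and $z$ over the vertex $[M_d]$, with $\ell_d=1$. Let $J=[0,d]$ and $\Delta=\det(\ell_a^{q^b})_{0\le a,b\le d}$. In the notation of Lemma \ref{lem:trop}, the equations reduce to $\Lambda_0=\dots=\Lambda_{d-1}=0$ and $\Lambda_{-1}+\Lambda_d=0$. Modulo the span of the vectors $\bar\ell,\dots,\bar\ell^{q^{d-1}}$, we have $\bar\ell^{q^d}\equiv(-1)^d\bar\Delta^{1-1/q}\,\bar\ell^{1/q}$. So \eqref{eq:tau} gives $\Lambda_d\ne0$ and $\Lambda_d^N=(-1)^h\bar\Delta^{q-1}$. The function $\beta_{d,0}y_d$ transforms by a faithful character of $\mu_N$. Hence the first covering over this vertex is
\begin{equation}\label{eq:one}
T^N=\varpi\Delta^{q-1}.
\end{equation}
This is the equation of Teitelbaum and Wang. By \cite[Lemme 4.8]{Jun}, it determines the global Kummer class.
\end{rem}

\section{Identification with the universal module}

\subsection{The quasi-isogeny}
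On a given chart, choose $r_0$ such that $\varpi^{r_0}z_j\in\varpi M_j$ for all $j$. For $r>r_0$, Lemma \ref{lem:int} shows that
\[
\phi_r(t)=\Exp\sum_{j=0}^d\gamma_j^{\varpi^rz_j}(t_j)
\]
has integral coefficients; the superscripts denote constant sequences. As a map to $X$, it does not depend on the frame. We have $\phi_{r+1}=\varpi\phi_r$ and
\begin{equation}\label{eq:logphi}
\Log_k\phi_r(t)=\varpi^r\sum_{i\ge k}z_i\,t_i^{q^{i-k}}.
\end{equation}
The $k$-th component of the logarithm of $\Pi\phi_r(t)-_X\phi_r(t^q)$ is $\varpi^rz_{k-1}t_{k-1}$. By \eqref{eq:small}, we get
\begin{equation}\label{eq:cong}
\Pi\phi_r(t)\equiv\phi_r(t^q),\qquad\phi_{r+1}(t)\equiv\phi_r(t^{q^h})\pmod{\varpi^{r-r_0}}.
\end{equation}

\begin{prop}\label{prop:rho}
Modulo $\varpi$, the map $\phi_r$ is an $\OC_D$-linear isogeny $\Phi\to X$ of degree $q^{h^2r}$. Hence $\rho=\varpi^{-r}\phi_r$ is a quasi-isogeny of height $0$ over the whole special fibre of $\hH$.
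\end{prop}

\begin{proof}
Let $\gamma$ be the reduction of $\gamma_j^{\varpi^rz_j}$. By \eqref{eq:cong}, $\Pi\gamma=V\gamma$. So $VF\gamma=\varpi\gamma=V^h\gamma$, and $F\gamma=V^d\gamma$. This relation presents the Cartier module of $H$. Thus $\phi_r$ is a homomorphism modulo $\varpi$. It is $\OC_D$-linear by \eqref{eq:logphi} and \eqref{eq:cong}.

In the standard frame, \eqref{eq:expand} gives
\[
\varpi^r\gamma_i=\sum_\pi\sgn(\pi)\,[u_\pi]\,\gamma_i^{\varpi^rz_{i+\pi(0)}},
\]
and all the curves on the right are integral for $r\ge2$. At the closed point $x_0=\dots=x_d=0$, we have $u_\pi=0$ for $\pi\ne1$. At this point $\phi_r$ is therefore given by the same series as multiplication by $\varpi^r$ on $X$, and has degree $q^{h^2r}$.

The degree, finite or not, is locally constant. Indeed, work over the perfection $B$ of a small connected affine open of the special fibre. The groups $\Phi$ and $X$ have the same height and dimension. So the determinant $u\in W(B)$ of $\phi_r$ on Dieudonné modules differs from its Frobenius by a unit. If $u=p^eu'$ and the image $\bar u'$ of $u'$ in $B$ is nonzero, then $\bar u'^{\,p}\in B^*\bar u'$, and connectedness forces $\bar u'\in B^*$. Since the special fibre is connected, the degree is $q^{h^2r}$ everywhere. We conclude by footnote \ref{fn}.
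\end{proof}

\subsection{End of the proof of Theorem \ref{thB}}\label{ss:end}
The pair $(X,\rho)$ defines a morphism $f\colon\hH\to\hH$ with $X=f^*\XG$. The curve $\gamma_0^\ell$ depends $K$-linearly on $\ell\in E$, and $\gamma_j^\ell=\Pi^j\gamma_0^\ell$. So, up to isogeny, $\rho$ is the composite of the two maps
\begin{equation}\label{eq:HE}
\Phi\longrightarrow H\otimes E\longrightarrow X,\qquad(t_j)\mapsto\sum_jt_j^{q^j}\otimes z_j,\qquad t\otimes\ell\mapsto\Exp\gamma_0^\ell(t).
\end{equation}
The first is constant and the second is $G^0$-equivariant. By Theorem \ref{th:dr}, there is a $K$-automorphism $\iota$ of $\SL_h$ such that $f(gz)=\iota(g)f(z)$ for $g\in\SL_h(K)$.

Differentiate this identity in $g$ and extend it $C$-linearly. We find that $\iota$ maps the stabilizer of $z\in\HH(C)$ in $\mathfrak{sl}_h(C)$ into the stabilizer of $f(z)$. In particular $\iota$ preserves the conjugacy class of stabilizers of points of $\mathbb P^d$. It is therefore conjugation by some $g_0\in\PGL_h(K)$. A point is determined by its stabilizer, so $f(z)=g_0z$ for all $z$. By flatness, $f=g_0$ on $\hH$.

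We normalize Drinfeld's isomorphism so that $g_0=1$. Then $X=\XG$, and Theorem \ref{thB} follows from Propositions \ref{prop:X} and \ref{prop:eq}.\qed

\section{Global equations for the coverings}

\subsection{The sections $\theta_a$}\label{ss:theta}
We recall Grothendieck's residue symbol (\cite[III.9]{Har}, \cite{SS}). Let $f=(f_0,\dots,f_d)$ be elements of $B[[t_0,\dots,t_d]]$, and suppose that there are relations $t_j^M=\sum_ic_{ji}f_i$. Then $\Res_f(g)$ is the coefficient of $(t_0\cdots t_d)^{M-1}$ in $g\det(c_{ji})$. It is independent of the relations, commutes with base change and vanishes on the ideal $(f)$. It has the following properties.
\begin{itemize}
\item[(R1)] If $f'=uf$ for an invertible matrix $u$, then $\Res_f(g)=\Res_{f'}(g\det u)$.
\item[(R2)] The pairing $\Res_f(gg')$ on the finite projective $B$-module $B[[t]]/(f)$ is perfect.
\item[(R3)] $\Res_f(g\Jac f)$ is the trace of $g$ on $B[[t]]/(f)$.
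\end{itemize}

Let $\Spec B\to\hH_\sigma$ be a morphism, so that $\varpi$ is nilpotent in $B$. Put $\mathcal R=\bigcup_rB[[Y^{1/q^{hr}}]]$, and let $\mathcal J\subset\mathcal R$ be the ideal of series whose exponents all lie in $I$. By \eqref{eq:cong},
\[
\phi(Y)=\phi_r(Y^{1/q^{hr}})
\]
is independent of $r$ for $r$ large, and $\Pi\phi(Y)=\phi(Y^q)$. It defines a homomorphism $\phi^*\colon B[[y]]\to\mathcal R$.

Let $P\in\XG(B)$, and let $f_i$ be the coordinates of $\phi(Y)-_{\XG}P$. The ideal $(f)$ contains powers of all the $Y_j$, by Proposition \ref{prop:rho}. For $g\in\mathcal J$, take $r$ large, put $t=Y^{1/q^{hr}}$, and define
\[
\mu_P(g)=\frac1{\beta_{0,0}\cdots\beta_{d,0}}\,\Res_f\Bigl(\frac g{t_0\cdots t_d}\Bigr)\in\omega_B,\qquad\theta_a(P)=\mu_P(Y^a).
\]
If $Y_j^M=\sum c_{ji}f_i$, the residue is the coefficient of $(Y_0\cdots Y_d)^M$ in $g\det(c_{ji})$. So it is independent of $r$, and $\theta_a(P)=0$ as soon as some $a_j>M$.

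A change of frame replaces $f$ by $uf$, where $u\equiv\mathrm{diag}(\beta_{i,0}/\beta'_{i,0})$ modulo $(f)$. By (R1), $\mu_P$ does not depend on the frame. Hence $\theta_a$ is a global section of $\omega$ on $\XG$. We define global sections $\kappa_{a,c}$ of $\omega$ on $\hH$ by
\begin{equation}\label{eq:defkappa}
\phi^*\theta_a=\sum_{c\in I_0}\kappa_{a,c}Y^c .
\end{equation}
We check in \ref{ss:ct} that they are given by \eqref{eq:kappa}. Over $B$, the exponents $c$ which occur have bounded denominators. So the sums in $(Q)$ and $(T_n)$ are finite for families with bounded support.

\subsection{Proof of the equations}
The assertion of Theorem \ref{thA} is local on $\Spec B$, so we work in a chart and trivialize $\omega$. For $g\in\mathcal J$, let $\Theta(g)\in B[[y]]$ be the function $P\mapsto\mu_P(g)$. If $g=\sum g_aY^a$, then $\Theta(g)=\sum g_a\theta_a$, and this sum converges $y$-adically. For $u\in B[[y]]$ we have $\phi^*u\equiv u(P)$ modulo $(f)$, whence
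\begin{equation}\label{eq:lin}
\Theta(\phi^*u\cdot g)=u\,\Theta(g).
\end{equation}
Apply (R2) at $P=0$ to the linear form $g\mapsto g(0)$. It gives an element $g\in\mathcal J$ with $\mu_0(g)=1$, so that $\Theta(g)$ is a unit. By \eqref{eq:lin}, there is $g_1\in\mathcal J$ with $\Theta(g_1)=1$, and $\Theta$ is surjective. Thus the $\theta_a$ topologically generate the $B$-module $B[[y]]$. In particular the family $(\theta_a(P))$ generates $B$ and determines $P$. It satisfies $(Q)$, by \eqref{eq:lin} with $u=\theta_a$ and $g=Y^b$.

Conversely, a solution of $(Q)$ with bounded support defines a linear form $\mu\colon\mathcal J\to B$, and $(Q)$ says that
\begin{equation}\label{eq:mu}
\mu(g)\,\mu(g')=\mu\bigl(\phi^*\Theta(g)\cdot g'\bigr)\qquad(g,g'\in\mathcal J).
\end{equation}
Taking $g=g_1$ gives $(\mu(g_1)-1)\mu=0$. If the solution generates $B$, then $\mu(g_1)=1$. Put $P(u)=\mu(\phi^*u\cdot g_1)$. Taking $g=\phi^*u\cdot g_1$ in \eqref{eq:mu} gives $P(u)\mu(g')=\mu(\phi^*u\cdot g')$. So $P$ is a $B$-algebra homomorphism. It kills a power of $(y)$ because the support is bounded, and so it is a point of $\XG(B)$. Finally $P(\Theta(g))=\mu(g)\mu(g_1)=\mu(g)$, that is, $\mu=\mu_P$. Therefore $(Q)$ defines $\XG$.

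We have $\Pi^nP=0$ if and only if $\theta_a(\Pi^nP)=\theta_a(0)=\kappa_{a,0}$ for all $a$. Since $\Pi^n\phi(Y)=\phi(Y^{q^n})$, formulas \eqref{eq:defkappa} and \eqref{eq:lin} give
\[
\bigl(\theta_a(\Pi^nP)-\kappa_{a,0}\bigr)\,\theta_b(P)=\sum_{c\ne0}\kappa_{a,c}\,\theta_{b+q^nc}(P).
\]
As the $\theta_b(P)$ generate $B$, the condition $\Pi^nP=0$ is equivalent to $(T_n)$.

Now let $z\in\HH(C)$, and let $\theta$ be a nonzero bounded solution of $(Q)$ which tends to $0$. For the supremum norm, $(Q)$ gives $\|\theta\|^2\le\|\theta\|$, so $\theta$ is integral. Choose $e$ such that $\theta\not\equiv0$ modulo $\varpi^e$. Over the local ring $\OC_C/\varpi^e$, the relation $(\mu(g_1)-1)\mu=0$ forces $\mu(g_1)$ to be a unit. So some $\theta_a$ is a unit. The description of the fibre follows by passing to the limit over $e$.

\subsection{Computation of the coefficients}\label{ss:ct}
We use the standard frame and a point $z\in\HH(C)$ with all $\delta_i>0$. Fix a rational number $s$ with $1<s<q$, and give $Y_i$ the valuation $s\alpha_i$. The term $z_iY_i^{q^{i-k}}$ of $L_k$ has Gauss valuation $f_k(i)$. By \eqref{eq:f}, this tends to $\infty$ as $i\to\pm\infty$ and has a strict minimum at $i=k$. So $z_kY_k$ strictly dominates $L_k$. In the same way, the linear term strictly dominates $\Log_k$. Hence $\Log$ maps the polydisc $\{s(y)\ge s\}$ isomorphically onto $\{v(w_k/z_k)\ge s\alpha_k\}$.

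\begin{lem}\label{lem:ct}
If $v(w_k/z_k)>s\alpha_k$ for all $k$, then
\[
\theta_a(\Exp w)=\CT\frac{Y^a}{\prod_{k=0}^d(L_k(Y)-w_k)} .
\]
\end{lem}

\begin{proof}
Take $r$ large, and put $e=q^{hr}$ and $Y=t^e$. By \eqref{eq:logphi}, $\Log_k\phi_r$ is the partial sum $L_k^{(r)}$ of $L_k$ over $i\ge k-hr$. Define $\theta_a^{(r)}$ over $\OC_C$ in the same way as $\theta_a$, with $\phi_r$ in place of $\phi$. Residues over $\OC_C$ are taken as limits modulo powers of $\varpi$. Since $\theta_a^{(r)}\to\theta_a$ and $L^{(r)}\to L$, it suffices to prove the formula for $\theta_a^{(r)}$ and $L^{(r)}$.

Both sides are analytic in $w$. The finite map $\phi_r$ is generically étale in characteristic $0$. So we may assume that the fibre $Z=\phi_r^{-1}(\Exp w)$ is reduced, and it then has $e^h$ points by Proposition \ref{prop:rho}. The logarithm of $\phi_r(t)-_{\XG}\Exp w$ is $L^{(r)}-w$. Hence (R3) gives
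\begin{equation}\label{eq:sum}
\theta_a^{(r)}(\Exp w)=\sum_{t\in Z}\frac{Y^a}{t_0\cdots t_d\,\Jac_tL^{(r)}} .
\end{equation}

Substitute $t_k=\varpi^{s\alpha_k/e}u_k$. Up to a constant factor, $L_k^{(r)}-w_k$ becomes $f'_k=u_k^e+\varepsilon_k(u)$, where $\varepsilon_k\in\OC_C\langle u\rangle$ has Gauss norm $<1$. The system $f'=0$ has $e^h$ solutions, with multiplicity, in the open unit polydisc. They lie in $Z$, because $\phi_r=\Exp\circ L^{(r)}$ there. So they are all the points of $Z$. By (R3) again, \eqref{eq:sum} can be computed as a residue with respect to $f'$.

Modulo any power of $\varpi$, we have $\varepsilon_k^M=0$ for $M$ large, and then
\[
u_k^{eM}=f'_k\sum_{n<M}(-\varepsilon_k)^nu_k^{e(M-1-n)}.
\]
By the definition of the symbol, $\Res_{f'}(g)$ is thus the constant term of $g\,u_0\cdots u_d/\prod_kf'_k$, expanded around the terms $u_k^e$. Returning to the variables $Y$ gives the formula.
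\end{proof}

In Lemma \ref{lem:ct}, rename the variable $Y'$. Take new variables $Y_i$ of valuation $s_1\alpha_i$, with $s<s_1<q$. The expansion in \eqref{eq:kappa} converges for the resulting Gauss valuation. Substitute $w=L^{(r)}(Y)$, take the coefficient of $Y^c$, and let $r\to\infty$. This shows that the sections defined by \eqref{eq:defkappa} are given by \eqref{eq:kappa}, and completes the proof of Theorem \ref{thA}.\qed

\section{Nonexistence of an equation in one variable}

\subsection{The points above a Gauss point}
In this section we work with Berkovich spaces over $C$. The affinoid over a vertex has a unique Shilov point, which we call the Gauss point of the vertex. The proof of the next lemma makes explicit, at this point, the isomorphism with the Lubin--Tate tower \cite{Fal,FGL,SW}.

\begin{lem}\label{lem:trans}
The group $\GL_h(\OC)$ acts transitively on the points of $\Sigma^n_C$ above the Gauss point of the standard vertex.
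\end{lem}

\begin{proof}
Let $C'/C$ be complete and algebraically closed. Let $z\in\HH(C')$ lie over the standard vertex, with $z_d=1$. The universal cover $\varprojlim_\Pi\XG_z(\OC_{C'})$ depends only on the reduction modulo $\varpi$, up to isogeny \cite[\S3.1]{SW}. By \eqref{eq:HE} it is identified, equivariantly, with $\widetilde H^h$, where $\widetilde H=\mathfrak m_{C'^\flat}$ carries the group law of $H$. On $\widetilde H$, the element $\varpi$ acts by $U\mapsto U^{q^h}$, and $\OC_D^*$ preserves the absolute value.

Passing to the limit in \eqref{eq:logphi}, the logarithm of the image in $\XG_z(\OC_{C'})$ of $U=(U_j)\in\widetilde H^h$ has components
\[
\sum_{j=0}^dz_j\lambda_m(U_j),\qquad\text{where}\quad\lambda_m(U)=\sum_{k\in\Z}\varpi^{-k}(U^{q^{m+hk}})^\sharp\quad(m\in\Z).
\]
In particular the maps $\lambda_m\colon\widetilde H\to C'$ are $K$-linear. A point of $\varprojlim_n\Sigma^n(C')$ above $z$ is thus given by a pair $(z,U)$, with $U\ne0$, for which these sums vanish.

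\emph{Step 1: $U$ determines $z$.} Write $U_j=\eta u_j$ with $\max|u_j|=1$. Let $m_0$ be minimal with $q^{m_0}Nv(\eta)\ge1$. For $m_0<m<m_0+h$, the term $k=0$ strictly dominates $\lambda_m$ at radius $|\eta|$. So $\sum_j\bar z_j\bar u_j^{q^m}=0$ for these $d$ values of $m$. If the $\bar u_j$ were linearly dependent over $\F_q$, these $d$ vectors $\bar u^{q^m}$ would span a nonzero subspace defined over $\F_q$. This contradicts (H1). So the $\bar u_j$ are independent, and so are the $d$ vectors. Hence $\bar u$ determines $\bar z$. Also the matrix $(\lambda_m(U_j))_{0\le m,j\le d}$ has rank $d$, and $U$ determines $z$.

\emph{Step 2: the Lubin--Tate period.} By Step 1, the $U_j$ are zeros of a nonzero linear combination of the $\lambda_m$. We write it
\[
R(U)=\sum_{m\in\Z}w_m(U^{q^m})^\sharp,\qquad w_{m+h}=w_m/\varpi .
\]
Its dominant terms at radius $|\eta|$ have indices in $[m_0,m_0+h]$. Their reduction is $\F_q$-linear and vanishes on the $h$ independent elements $\bar u_j$. So both extreme indices occur, and $q^{m_0}Nv(\eta)=1$. We may therefore take $\eta\in C^\flat$.

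Normalize $R$ by $w_{m_0}(\eta^{q^{m_0}})^\sharp=1$. It is then determined by the $d$ integral elements $w'_m=w_m(\eta^{q^m})^\sharp$, for $m_0<m<m_0+h$. The $\bar u_j$, and hence the $\bar z_j$, are algebraic over $\bar\F_q(\bar w')$. If $z$ lies over the Gauss point, the $\bar w'_m$ are therefore algebraically independent. In other words, $w'$ lies over the Gauss point of the unit polydisc over $C$.

\emph{Step 3: the zeros of $R$.} The relation $R(U^{q^h})=\varpi R(U)$ determines the whole Newton polygon of $R$. It shows that the nonzero zeros have absolute values $|\eta|^{q^{hk}}$, with $k\in\Z$. For a zero of absolute value $|\eta|$, the residue of its quotient by $\eta$ lies in $\sum\F_q\bar u_j$. By successive approximation, every zero of absolute value at most $|\eta|$ lies in $\sum_j\OC U_j$.

\emph{Conclusion.} Two points as in the statement lift to pairs $(z,U)$ and $(z,\delta U)$, with $\delta\in\OC_D^*$. These pairs have the same $\eta$ and $m_0$. By Step 2, their periods $w'$ define the same Berkovich point. After embedding $C'$ in two ways, over $C$, into a larger field, we obtain lifts $(z,U)$ and $(z',U')$ with the same $R$. By Step 3, $U'=gU$ for a matrix $g$ with entries in $\OC$. It is invertible, because the $\bar u'_j$ are independent. By Step 1, the corresponding element of $\GL_h(\OC)$ carries the first lift to the second.
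\end{proof}

\subsection{End of the proof of Theorem \ref{thC}}
Let $\Gamma=(\OC_D/\Pi^n)^*$ and $\tilde N=N/(q-1)$. Let $\Gamma'$ be the normal subgroup of $\Gamma$ generated by $\mu_{\tilde N}$. We first show that $\Gamma'$ fixes every point above the Gauss point of any vertex.

The actions of $\Gamma$ and $\GL_h(\OC)$ commute. So, by Lemma \ref{lem:trans}, all the points above the standard Gauss point have the same stabilizer in $\Gamma$, and this stabilizer is normal. The polynomial $\bar\Delta$ has simple factors, so \eqref{eq:one} shows that the image of the stabilizer in $\F_{q^h}^*$ is $\mu_{\tilde N}$. The stabilizer thus contains an element of order $\tilde N$. This element is conjugate to a generator of $\mu_{\tilde N}$, by the Schur--Zassenhaus theorem. Hence the stabilizer contains $\Gamma'$. Since $\Gamma'$ is stable under conjugation by $\Pi$, the same holds at every vertex, by \ref{ss:mod}.

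Let $u$ be an invertible function on $\Sigma^n_C$ and let $g\in\Gamma'$. Then $gu/u$ has absolute value $1$ above all the Gauss points. By (H2), the coefficients of its characteristic polynomial are bounded on $\HH_C$. They are therefore constant \cite[Lemma 3]{Ber}, and $gu/u$ is locally constant. Each connected component contains a fixed point of $\Gamma'$, so it is stable under $\Gamma'$. On each component, $g\mapsto gu/u$ is thus a character. It follows that $u$ is fixed by $[\Gamma',\Gamma']$.

For $n\ge2$ the group $\Gamma'$ is not abelian. Indeed, a generator $\zeta$ of $\mu_{\tilde N}$ satisfies $\zeta^{q-1}\ne1$. Its commutator with $1+\Pi$ lies in $\Gamma'$ and is congruent to $1+(\zeta^{1-q}-1)\Pi$ modulo $\Pi^2$, so it does not commute with $\zeta$. Choose $g\ne1$ in $[\Gamma',\Gamma']$, and let $e$ be its order. It acts trivially on $\Sigma^1$.

Suppose that a function $T$ separates the points of every fibre of $\Sigma^n_C\to\Sigma^1_C$. Then $u=gT-T$ is invertible, hence fixed by $g$. This gives $0=g^eT-T=eu$, a contradiction.\qed

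\end{document}
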